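\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GSBD}{\mathrm{GSBD}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hexagonal Crack Patterns in Brittle Films]{Hexagonal Crack Patterns in Shrinking Brittle Films via Dimension Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that minimization of the Griffith energy breaks a thin, isotropically shrinking film on an elastic foundation into regular hexagons. The result is asymptotic: the fragments are wide compared with the thickness, and small compared with the film and with its shear-lag length. We find the sharp constant in the minimal energy and the size of the hexagons, and we show that all almost minimizers display this pattern. Nothing is assumed about the cracks.

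A dimension reduction turns the three-dimensional problem into the minimization of interface length plus second moments among planar partitions, with no constraint on the number, the area, or the shape of the cells. We show that the honeycomb is optimal and stable for this reduced problem.

The result also covers the standard two-dimensional model of thin film fracture in the limit of large loads.
\end{abstract}

\maketitle

\section{Introduction}

The polygonal cracks of drying mud, of coatings, and of cooling lava are among the most familiar patterns in solid mechanics. When the cracks are allowed to rearrange, for instance through cycles of wetting and drying, the network is seen to approach a hexagonal one (see \cite{Goe}). A customary explanation is that hexagons make the energy as small as possible.

The variational theory of fracture \cite{FM} turns this explanation into a precise question. A film $\omega\subset\R^2$ which is attached to a substrate and shrinks by a strain $t$ is commonly described by
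\begin{equation}\label{eq:2d}
 \frac12\int_\omega \mathbb A\bigl(e(u)+tI\bigr):\bigl(e(u)+tI\bigr)\dd x+\kappa\HH^1(J_u)+\frac k2\int_\omega|u|^2\dd x,
\end{equation}
where $e(u)$ is the symmetric gradient of the displacement, $J_u$ is the crack, $\mathbb A$ is the stiffness tensor, $\kappa$ is the toughness, and $k$ is the stiffness of the foundation (see \cite{XH,LBBHM}, and \cite{BH} for related asymptotic derivations). The one-dimensional problem is analyzed in \cite{LBMM}. In higher dimension, polygonal crack networks have been computed for this and similar models in \cite{BMMS,FY,LBBHM,Neg}. To our knowledge, it has not been proved in any regime that a Griffith energy selects hexagons among all cracks.

The closest rigorous results concern planar partitions. The honeycomb minimizes the perimeter among partitions into cells of equal area, by Hales' theorem \cite{Hal} (see \cite{CDM} for a stability result and \cite{NN} for periodic tilings with almost equal areas). It minimizes the sum of the second moments of a given number of cells, by Fejes T\'oth's theorem \cite{FT}. Bourne, Peletier, and Theil \cite{BPT} proved crystallization for the sum of the second moments and of the square roots of the areas (see also \cite{BC}). In their problem the length of the interfaces does not appear, and optimal cells are automatically convex polygons. Convexity is assumed in \cite{BFVV}. None of these results applies to \eqref{eq:2d}: a crack need not cut out any fragment, and fragments need not be convex or of equal size.

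In this paper we answer the question for large loads. We start from a three-dimensional film of thickness $h$, where cracks may also be inclined or horizontal, and obtain the statement for \eqref{eq:2d} as a corollary. In the regime \eqref{eq:regime} below, the minimal energy per unit area is asymptotic to
\[
 \tfrac12\bigl(15\,k\,t^2\kappa^2h^2\bigr)^{1/3},
\]
and every almost minimizer consists, up to a negligible part, of freely shrinking regular hexagons of side $\bigl(8\sqrt3\,\kappa h/(5kt^2)\bigr)^{1/3}$. We do not claim exact periodicity for fixed parameters, and we do not treat irreversible evolutions.

Section~\ref{sec:model} contains the precise statement and the dimension reduction. It builds on the idea used by Almi, Belz, Micheletti, and Perotto \cite{ABMP} for brittle shells. Once the thickness is scaled to one, the transverse component of the crack normal carries a diverging weight. Freezing this weight and using lower semicontinuity shows that the limit cracks are vertical (see also \cite{AT,BH} for plates). We apply this argument at the scale of a single fragment. There the in-plane strain is penalized too, so that the limit objects are planar partitions.

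In Section~\ref{sec:honey} we solve the reduced problem. The crack length is estimated by adapting the scheme of \cite{Hal}, and the moments by means of power diagrams, as in \cite{BPT}. Section~\ref{sec:film} carries the result back to the film. An elementary inequality for closed curves is proved in the Appendix.

\section{The Two-Dimensional Model}\label{sec:model}

We identify $\R^2$ with $\R^2\times\{0\}$ and write $|\cdot|$ for the Lebesgue measure. For sets of finite perimeter and Caccioppoli partitions we refer to \cite{AFP}. Given a bounded Lipschitz open set $U\subset\R^3$, the space $\GSBD^2(U)$ of \cite{DM} consists of the generalized special functions of bounded deformation $z$ with $e(z)\in L^2$ and $\HH^2(J_z)<\infty$. The normal to $J_z$ is $\nu=(\nu',\nu_3)$, and the trace on $\partial U$ is $\bar z$. For an invertible matrix $M$, the map $z\mapsto M^\top z(M\,\cdot)$ preserves this class. We use the following known facts.

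\begin{itemize}
\item[(F1)] Fix $\xi\ne0$. Along almost every line parallel to $\xi$, the function $s\mapsto z(x+s\xi)\cdot\xi$ is absolutely continuous on each segment in $U$ that misses $J_z$. Its derivative is $e(z)\xi\cdot\xi$, and its limit at an endpoint on $\partial U$ is $\bar z\cdot\xi$ (see \cite[Sections 5, 8, 9]{DM}).
\item[(F2)] Let $\|e(z_n)\|_{L^2}+\HH^2(J_{z_n})$ be bounded, and let $\limsup_n|\{|z_n|>T\}|\to0$ as $T\to\infty$. Then a subsequence converges in measure to some $z\in\GSBD^2(U)$, with $e(z_n)\rightharpoonup e(z)$ and $\HH^2(J_z\cap U')\le\liminf_n\HH^2(J_{z_n}\cap U')$ for all open $U'\subset U$ (see \cite[Theorem 11.3]{DM} or \cite[Theorem 1.1]{CC1}).
\item[(F3)] If $z\in\GSBD^2(U)$ and $e(z)=0$, then $z$ is an infinitesimal rigid motion on each set of a Caccioppoli partition of $U$. This is due to \cite{CGP} in $\mathrm{SBD}$. In $\GSBD^2$ it follows by applying \cite[Theorem 1.1]{CC2} to the multiples $nz$ and dividing by $n$.
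\end{itemize}

The second moment of a regular $N$-gon of unit area about its center is
\[
 \mu_N:=\frac1{2N}\Bigl(\frac13\tan\frac\pi N+\cot\frac\pi N\Bigr)>\frac1{2\pi}.
\]
We set $\mu:=\mu_6=5/(18\sqrt3)$ and $p:=12^{1/4}$. The regular hexagon of unit area has perimeter $2p$, and $\mu p^2=5/9$.

\subsection{The Reference Model}
Fix a bounded Lipschitz open set $\omega\subset\R^2$ and a tensor $\C$ which is positive definite on symmetric $3\times3$ matrices. The film occupies $\Omega_h:=\omega\times(0,h)$, and its lower face rests on an elastic foundation. For $u\in\GSBD^2(\Omega_h)$ we define
\begin{equation}\label{eq:3d}
 \E(u):=\frac12\int_{\Omega_h}\C\bigl(e(u)+tI\bigr):\bigl(e(u)+tI\bigr)\dd x+\kappa\HH^2(J_u)+\frac k2\int_\omega|\bar u|^2\dd x'.
\end{equation}
The relevant length and energy are
\[
 \ell:=\Bigl(\frac{p\kappa h}{\mu kt^2}\Bigr)^{1/3},\qquad
 \E_*:=\frac32\mu kt^2\ell^2|\omega|=\frac12\bigl(15\,kt^2\kappa^2h^2\bigr)^{1/3}|\omega|.
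\]
The positive parameters $h,t,\kappa,k$ depend on an index $n$, which we often omit. We only require that, as $n\to\infty$,
\begin{equation}\label{eq:regime}
 \ell\to0,\qquad \rho:=\frac h\ell\to0,\qquad \Lambda:=\frac h{\mu k\ell^2}\to\infty.
\end{equation}
The last condition says that $\ell$ is small compared with the shear-lag length $\sqrt{h/k}$. Our main result reads as follows.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:regime}. Then
\begin{equation}\label{eq:main}
 \inf\E=(1+o(1))\,\E_*.
\end{equation}
Moreover, every sequence $u_n$ with $\E(u_n)=(1+o(1))\E_*$ has the following properties.
\begin{itemize}
\item[(i)] For each $\delta\in(0,1)$ there are $(1+o(1))|\omega|/\ell^2$ pairwise disjoint closed regular hexagons $H\subset\omega$, of area $(1-\delta)\ell^2$ and with centers $c_H$, such that
\[
 \sum_H\Bigl[\kappa\HH^2\bigl(J_{u_n}\cap(H\times(0,h))\bigr)+k\int_H|\bar u_n+t(x'-c_H)|^2\dd x'\Bigr]=o(\E_*).
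\]
\item[(ii)] The three terms of $\E(u_n)$, divided by $\E_*$, tend to $0$, $\frac23$, and $\frac13$, respectively.
\end{itemize}
\end{theorem}

The proof is given in Section~\ref{sec:film}.

\begin{remark}
In (i) we may let $\delta\to0$ slowly. The hexagons then cover all of $\omega$ but a vanishing fraction, and almost all of the crack lies in the gaps between them. Around all points outside a set of vanishing measure, every limit of the packing magnified by $1/\ell$ is a tiling by regular hexagons of unit area, that is, a honeycomb. Its orientation may depend on the point.
\end{remark}

\begin{corollary}\label{cor:2d}
Fix $\kappa,k>0$ and a positive definite $\mathbb A$, and let $t\to\infty$. Then Theorem~\ref{thm:main} holds for the functional \eqref{eq:2d} on $\GSBD^2(\omega)$, with $h=1$ in the definitions of $\ell$ and $\E_*$, with $u_n$ in place of $\bar u_n$, and with $\kappa\HH^1(J_{u_n}\cap H)$ as the crack term in \textup{(i)}.
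\end{corollary}

\subsection{Dimension Reduction}
We measure lengths in units of $\ell$ by setting $u(x)=t\ell\,v(x/\ell)$ and $\omega_n:=\omega/\ell$. For a Borel set $D\subset\R^2$ let
\begin{align*}
 S_n(v;D)&:=\rho^{-1}\HH^2\bigl(J_v\cap(D\times(0,\rho))\bigr),\\
 \F_n(v;D)&:=\frac\Lambda\rho\int_{D\times(0,\rho)}\C\bigl(e(v)+I\bigr):\bigl(e(v)+I\bigr)+\frac2pS_n(v;D)+\frac1\mu\int_D|\bar v|^2 .
\end{align*}
A change of variables gives
\begin{equation}\label{eq:scaling}
 \frac{\E(u)}{\E_*}=\frac{\F_n(v;\omega_n)}{3|\omega_n|}.
\end{equation}

Let $Q\subset\R^2$ be an open square. A \emph{marked partition} $\PP=(E_i,c_i)_i$ of $Q$ is a Caccioppoli partition into sets $E_i$ of positive area, together with points $c_i\in\R^2$. We put $\Gamma_\PP:=Q\cap\bigcup_i\partial^*E_i$ and $w_\PP(y):=-(y-c_i)$ for $y\in E_i$. The reduced energy is
\[
 \G(\PP):=\frac2p\HH^1(\Gamma_\PP)+\frac1\mu\sum_i\int_{E_i}|y-c_i|^2\dd y .
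\]

\begin{proposition}\label{prop:red}
Let $v_n\in\GSBD^2(Q\times(0,\rho))$ satisfy $\sup_n\F_n(v_n;Q)<\infty$. Then there are a subsequence and a marked partition $\PP$ of $Q$ such that $w_\PP\in L^2(Q)$ and
\begin{gather}
 \HH^1(\Gamma_\PP\cap D)\le\liminf_nS_n(v_n;D)\quad\text{for all open }D\subset Q,\label{eq:lsc}\\
 \int_Q|\bar v_n|^2=\int_Q|w_\PP|^2+\int_Q|\bar v_n-w_\PP|^2+o(1).\label{eq:pyth}
\end{gather}
In particular, $\G(\PP)\le\liminf_n\F_n(v_n;Q)$.
\end{proposition}

\begin{proof}
Let $U:=Q\times(0,1)$, with points $(y,s)$. Set $M_\rho:=\operatorname{diag}(1,1,\rho)$ and $z_n:=M_\rho\,(v_n+\mathrm{id})\circ M_\rho$. Then
\begin{equation}\label{eq:z}
 \|e(z_n)\|_{L^2(U)}^2\le\frac C\Lambda,\qquad
 S_n(v_n;D)=\int_{J_{z_n}\cap(D\times(0,1))}|(\nu',\nu_3/\rho)|\dd\HH^2 .
\end{equation}
On the lower face, $\bar z_{n,\alpha}=\bar v_{n,\alpha}+y_\alpha$ is bounded in $L^2(Q)$ for $\alpha=1,2$, and $\bar z_{n,3}=\rho\bar v_{n,3}\to0$ in $L^2(Q)$.

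We first compare $z_n$ with its trace. Let $\xi=\mathbf e_3+\theta\mathbf e_\alpha$ with $0\le\theta<1$. Consider the points $y\in Q$ for which the segment $\{y+s\xi:0<s<1\}$ leaves $U$ or meets $J_{z_n}$. By the area formula and \eqref{eq:z}, they form a set of area at most
\[
 C\theta+\int_{J_{z_n}}|\nu\cdot\xi|\dd\HH^2\le C(\theta+\rho).
\]
For almost all other $y$, (F1) gives
\[
 \bigl|\bigl(z_n(y+s\xi)-\bar z_n(y)\bigr)\cdot\xi\bigr|\le2\int_0^1|e(z_n)(y+s'\xi)|\dd s',
\]
and the integral of the right-hand side over these $y$ tends to zero. The choice $\theta=0$ shows that $z_{n,3}\to0$ in measure. We extend $z_n$ by zero outside $U$. For $\theta>0$ and every $\eps>0$ it follows that
\begin{equation}\label{eq:shear}
 \limsup_n\bigl|\{(y,s)\in U:|z_{n,\alpha}(y+s\theta\mathbf e_\alpha,s)-\bar z_{n,\alpha}(y)|>\eps\}\bigr|\le C\theta .
\end{equation}
Hence $\limsup_n|\{|z_{n,\alpha}|>T+1\}|\le C\theta+CT^{-2}$ for all $\theta$, and (F2) applies. Along a subsequence, $z_n\to z$ in measure, with $e(z)=0$ and $z_3=0$.

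By (F3), $z$ is rigid on each set $P_i$ of a Caccioppoli partition. After merging sets, the rigid motions are pairwise distinct. Two of them agree at most on a line, so that $J_z=U\cap\bigcup_i\partial^*P_i$ up to an $\HH^2$-null set.

We now freeze the weight in \eqref{eq:z}, as in \cite{ABMP}. For fixed $\tilde\rho>0$, apply (F2) to $M_{\tilde\rho}^{-1}z_n\circ M_{\tilde\rho}^{-1}$. Since $\rho\le\tilde\rho$ for large $n$, we get
\[
 \int_{J_z\cap(D\times(0,1))}|(\nu',\nu_3/\tilde\rho)|\dd\HH^2\le\liminf_nS_n(v_n;D)
\]
for all open $D\subset Q$. Letting $\tilde\rho\to0$ yields $\nu_3=0$ on $J_z$. Thus $P_i=E_i\times(0,1)$ for a Caccioppoli partition $(E_i)$ of $Q$, and \eqref{eq:lsc} holds.

Since $z_3=0$, the rigid motions are planar and $z$ does not depend on $s$. In \eqref{eq:shear} we may replace $z_{n,\alpha}$ by $z_\alpha$. Letting $\theta\to0$ and using the continuity of translations in measure, we find that $\bar z_{n,\alpha}\to z_\alpha$ in measure on $Q$. Therefore the in-plane part of $\bar v_n$ converges to $z-y$ weakly in $L^2(Q)$.

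On $E_i$ the map $z-y$ is affine, with invertible linear part $y\mapsto-y+\gamma_iy^\perp$ for some $\gamma_i\in\R$. Let $c_i$ be its zero. Then $z-y=w_\PP+\gamma_i(y-c_i)^\perp$ on $E_i$, and the two summands are orthogonal. Hence $w_\PP\in L^2(Q)$ and $\int_Q\bar v_n\cdot w_\PP\to\int_Q|w_\PP|^2$, which is \eqref{eq:pyth}.
\end{proof}

\section{Optimality of the Honeycomb for the Reduced Model}\label{sec:honey}

The honeycomb with cells of unit area, marked with their centers, has reduced energy $2+1=3$ per cell. This value cannot be improved.

\begin{theorem}\label{thm:part}
Every marked partition $\PP$ of a square of side $R$ satisfies
\begin{equation}\label{eq:part}
 \G(\PP)\ge3R^2-8R/p .
\end{equation}
Let $\PP_m$ be marked partitions of squares of side $R_m\to\infty$, with $\G(\PP_m)\le(3+o(1))R_m^2$. Then there are sets of indices $I_m$ and regular hexagons $H_i$ of unit area centered at $c_i$, $i\in I_m$, such that
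\[
 \#I_m=(1+o(1))R_m^2\qquad\text{and}\qquad\max_{i\in I_m}|E_i\triangle H_i|\to0 .
\]
\end{theorem}

We estimate the two terms of $\G$ separately in terms of the areas of the cells, and prove the theorem at the end of the section.

\subsection{A Lower Bound for the Crack Length}
Define
\[
 q(A):=1+A-\tfrac{24}{25}(A-1)^2=3A-A^2+\tfrac1{25}(A-1)^2
\]
and $\varphi(A):=\min\{8A,\,q(\min\{A,\frac32\})\}$. Note that $q(\frac32)=2.26$. The function $\varphi$ is concave and nondecreasing, with $\varphi(0)=0$. In particular, it is subadditive. We shall use that
\begin{align}
 \varphi(r^2)&\le0.76\,r&&\text{if }0\le r\le1/\sqrt{30},\label{eq:small}\\
 2r-q(r^2)&=(r-1)^2\bigl(0.96(r+1)^2-1\bigr)\ge\tfrac13(r-1)^2&&\text{if }r\ge1/\sqrt{30}.\label{eq:large}
\end{align}
For \eqref{eq:small}, observe that $8r^2\le0.76r$ if $r^2\le0.009$. On the remaining interval, $q(r^2)\le0.04+2.92r^2\le0.76r$, as one checks at its endpoints. In particular, $\varphi(A)\le2\sqrt A$ for all $A$.

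We set $\sigma:=2\sqrt\pi/p=1.9046\ldots$ The \emph{secant area} $x$ of an oriented arc is the signed area of the closed curve formed by the arc and its chord. Following \cite{Hal}, we truncate it, setting $\tau(x):=\max\{-\frac14,\min\{x,\frac14\}\}$. If the arc has length $l$, the isoperimetric inequality for the arc and its mirror image gives $2\pi|x|\le l^2$. Hence
\begin{equation}\label{eq:dido}
 |\tau(x)|\le\tfrac12\sqrt{|x|}\le\tfrac38\,l/p .
\end{equation}

The next lemma is a variant of Hales' hexagonal isoperimetric inequality. His right-hand side $2\min\{1,A\}$ has a corner at $A=1$ and is too small for a problem where the areas are free.

\begin{lemma}\label{lem:cell}
Let a counterclockwise simple closed polygonal curve of length $pL$ enclose the area $A$. Divide it into $N\ge2$ arcs, with secant areas $x_j$. If $N\ge6$ or $A\ge1/30$, then
\[
 L+\sum_{j=1}^N\tau(x_j)+0.03\,(N-6)\ge\varphi(A).
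\]
\end{lemma}

The proof is postponed to Appendix~\ref{app}. We sum this inequality over the cells by the method of \cite{Hal}.

\begin{proposition}\label{prop:length}
Every marked partition $\PP$ of a square $Q$ of side $R$ satisfies
\[
 \frac2p\bigl(\HH^1(\Gamma_\PP)+4R\bigr)\ge\sum_i\varphi(|E_i|).
\]
\end{proposition}

\begin{proof}
We first show that every finite plane graph $\Gamma$ with straight edges satisfies
\begin{equation}\label{eq:graph}
 \frac2p\HH^1(\Gamma)\ge\sum_F\varphi(|F|),
\end{equation}
where $F$ runs over the bounded faces. Suppose that $\Gamma$ is a counterexample with the least number of edges and without isolated vertices.

The outer boundary of a bounded face $F$ is a cycle. It bounds a face of one of the blocks (maximal $2$-connected subgraphs) of $\Gamma$, and that face contains $F$. Distinct faces have distinct outer boundaries. As $\varphi$ is nondecreasing, the inequalities \eqref{eq:graph} for the blocks would imply the one for $\Gamma$. Hence $\Gamma$ is $2$-connected. It is not a cycle, because $2\sigma\sqrt A\ge\varphi(A)$. Consequently every face $F$ is bounded by a simple closed curve, which the vertices of degree at least three divide into $N_F\ge2$ arcs.

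Suppose that a bounded face has $N_F\le5$ and $|F|<1/30$, and delete its longest arc. By the isoperimetric inequality and \eqref{eq:small}, the left-hand side of \eqref{eq:graph} decreases by at least $\frac25\sigma\sqrt{|F|}\ge\varphi(|F|)$. The face merges with a neighbor, so the right-hand side decreases by at most $\varphi(|F|)$. This contradicts minimality. Thus Lemma~\ref{lem:cell} applies to every bounded face.

By Euler's formula, the sum of $N_F-6$ over all faces is at most $-12$, so the sum over the bounded ones is negative. When we add the inequalities of Lemma~\ref{lem:cell}, an arc of length $l$ between two bounded faces contributes $2l/p$, since $\tau$ is odd. An arc of the unbounded face contributes at most $2l/p$, by \eqref{eq:dido}. We obtain \eqref{eq:graph}, a contradiction.

Now merge all the sets $E_i$ with $i>i_0$ into one. By \cite{BCG}, a finite Caccioppoli partition of $Q$ is an $L^1$-limit of polygonal partitions whose interface lengths converge to its own. Apply \eqref{eq:graph} to the union of these interfaces with $\partial Q$. Each polygonal phase is a union of faces, and $\varphi$ is subadditive and continuous. This gives the assertion with the sum restricted to $i\le i_0$, and $i_0$ is arbitrary.
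\end{proof}

\subsection{A Lower Bound for the Moments}
We recall two classical facts (see \cite{FT,MB} and \cite[Section 2]{BPT}).
\begin{itemize}
\item[(F4)] Let $V$ be a convex polygon with at most $N$ sides, $c\in\R^2$, and $g$ nondecreasing. Then $\int_Vg(|y-c|)\dd y\ge\int_{V^*}g(|y|)\dd y$, where $V^*$ is a regular $N$-gon of area $|V|$ centered at $0$. For $g(r)=r^2$, equality holds only if $V$ is a regular $N$-gon centered at $c$.
\item[(F5)] In a tiling of a square by finitely many convex polygons, the average number of sides is at most six.
\end{itemize}
A truncated form of (F4) will allow us to leave very small cells out of the count in (F5).

\begin{lemma}\label{lem:moment}
For $V$, $N$, $c$ as in \textup{(F4)} and $a>0$, we have
\[
 \int_V\min\Bigl\{\frac{|y-c|^2}\mu-2a,\ 2a\Bigr\}\dd y\ge-\frac\mu{\mu_N}a^2 .
\]
\end{lemma}

\begin{proof}
By (F4) we may take $V$ regular and centered at $c$. Let $\Psi(A)$ be the integral when $|V|=A$. Its derivative is the mean of the integrand over $\partial V$, so $\Psi$ is convex. The squared circumradius of $V$ is
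\[
 \frac{2(1+\tan^2(\pi/N))}{1+\frac13\tan^2(\pi/N)}\,\mu_NA\le4\mu_NA .
\]
Hence the truncation is inactive for $A\le A_0:=a\mu/\mu_N$, and there $\Psi(A)=\mu_NA^2/\mu-2aA$. Since $\Psi'(A_0)=0$, the minimum of $\Psi$ is $\Psi(A_0)=-\mu a^2/\mu_N$.
\end{proof}

For all $a\in\R$ and $N\ge3$ we have
\begin{equation}\label{eq:sides}
 \frac\mu{\mu_N}a^2\le a^2+\frac{(a-1)^2}{40}+0.006\,(N-6)-0.0005\cdot\mathbf 1_{\{N\ne6\}}.
\end{equation}
Indeed, with $\beta_N:=\mu/\mu_N-1$, the maximum of $\beta_Na^2-\frac1{40}(a-1)^2$ is $\beta_N/(1-40\beta_N)$. The formula for $\mu_N$, and $\mu_N>1/(2\pi)$ in the last column, give the following upper bounds:
\[
\begin{array}{c|cccccc}
 N&3&4&5&6&7&\ge8\\\hline
 \beta_N&-0.166&-0.0377&-0.0091&0&0.0037&0.0077\\
 \beta_N/(1-40\beta_N)&-0.021&-0.015&-0.0066&0&0.0044&0.0112
\end{array}
\]

\begin{proof}[Proof of Theorem~\ref{thm:part}]
Let $A_i:=|E_i|$ and $I:=\{i:\varphi(A_i)<8A_i\}$. This set is finite, since $A_i>1/200$ for $i\in I$. We may assume that it is not empty, as otherwise \eqref{eq:master} below follows directly from Proposition~\ref{prop:length}. For $i\in I$ put
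\[
 a_i:=\min\{A_i,2\},\qquad f_i(y):=\frac{|y-c_i|^2}\mu-2a_i,\qquad f:=\min\Bigl\{4,\min_{i\in I}f_i\Bigr\}.
\]
Let $V_i:=\{y\in Q:f_i(y)\le f_j(y)\text{ for all }j\in I\}$. If several $f_i$ coincide, we keep one of the corresponding sets and declare the others empty. The differences $f_i-f_j$ are affine. So the $V_i$ of positive area are convex polygons, with $N_i$ sides, which tile $Q$. For the other $i\in I$ we set $N_i:=3$. By (F5) and Lemma~\ref{lem:moment},
\[
 \sum_{i\in I}(N_i-6)\le0,\qquad D_i:=\int_{V_i}\min\{f_i,4\}\dd y+\frac\mu{\mu_{N_i}}a_i^2\ge0 .
\]
Since $f\le4$, we have
\[
 \frac1\mu\sum_i\int_{E_i}|y-c_i|^2\ge\sum_{i\in I}\Bigl(2a_iA_i+\int_{E_i}(f_i-f)\Bigr)+\int_Qf-4\sum_{i\notin I}A_i ,
\]
and $\int_Qf=\sum_{i\in I}(D_i-\mu a_i^2/\mu_{N_i})$. Using \eqref{eq:sides} and Proposition~\ref{prop:length}, we arrive at
\begin{equation}\label{eq:master}
 \G(\PP)-3R^2+\frac{8R}p\ge\sum_i\Theta_i+\sum_{i\in I}\Bigl(0.0005\cdot\mathbf 1_{\{N_i\ne6\}}+D_i+\int_{E_i}(f_i-f)\Bigr),
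\end{equation}
where $\Theta_i:=A_i$ for $i\notin I$, and
\[
 \Theta_i:=\varphi(A_i)+2a_iA_i-a_i^2-\tfrac1{40}(a_i-1)^2-3A_i\qquad\text{for }i\in I.
\]
Let $i\in I$. If $A_i\le\frac32$, then $\Theta_i=(\frac1{25}-\frac1{40})(A_i-1)^2$. If $\frac32\le A_i\le2$, then
\[
 \Theta_i=0.01+(A_i-\tfrac32)^2-\tfrac1{40}(A_i-1)^2\ge(\tfrac1{26}-\tfrac1{40})(A_i-1)^2
\]
by the Cauchy--Schwarz inequality. If $A_i\ge2$, then $\Theta_i=A_i-1.765$. Thus $\Theta_i\ge\frac1{200}A_i\min\{1,(A_i-1)^2\}$ for every $i$, and \eqref{eq:part} follows.

We turn to the second assertion. For $\PP_m$, the right-hand side of \eqref{eq:master} is $o(R_m^2)$. If $\eps_m\to0$ slowly enough, the cells with $|A_i-1|>\eps_m$ have total area $o(R_m^2)$, and the set
\[
 I_m':=\{i\in I:|A_i-1|\le\eps_m,\ N_i=6,\ D_i\le\eps_m\}
\]
has $(1+o(1))R_m^2$ elements.

We claim that, uniformly in $i\in I_m'$, the polygon $V_i$ is at Hausdorff distance $o(1)$ from a regular hexagon $H_i$ of unit area centered at $c_i$. Take any sequence $i=i_m\in I'_m$ and translate $c_i$ to the origin. Then $\int_{V_i}\min\{f_i,4\}\to-1$. The integrand is at least $-4$ and equals $4$ outside a fixed disc. So $|V_i|$ is bounded from above, and the area of $V_i$ within this disc is bounded from below. By convexity, the $V_i$ are uniformly bounded. A subsequence converges to a convex polygon $V$ with at most six sides, and $\int_V\min\{g,4\}=-1$ for $g(y):=|y|^2/\mu-2$. Lemma~\ref{lem:moment} gives $\int_V\min\{g,2\}\ge-1$, so that $g\le2$ on $V$. Hence, by (F4),
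\[
 -1=\int_Vg\ge|V|^2-2|V| .
\]
It follows that $|V|=1$ and that equality holds in (F4). This proves the claim.

It remains to compare $E_i$ with $V_i$. For large $m$ and $i\in I_m'$, the polygon $V_i$ contains the disc of radius $\frac12<\frac1p$ about $c_i$. Thus $|c_i-c_j|\ge1$ for distinct $i,j\in I_m'$. The affine function $f_i-f_j$ is then nonnegative on $V_j$ and has slope at least $2/\mu$. So $f_i-f\ge2\theta/\mu$ on the set $V_j^\theta$ of points of $V_j$ at distance at least $\theta$ from $\partial V_j$. For each $\theta>0$ we obtain
\[
 \sum_{i\in I_m'}|E_i\setminus V_i|\le\Bigl|Q\setminus\bigcup_{j\in I_m'}V_j^\theta\Bigr|+\frac\mu{2\theta}\sum_{i\in I_m'}\int_{E_i}(f_i-f)\le(C\theta+o(1))R_m^2 .
\]
The left-hand side is therefore $o(R_m^2)$. Discarding $o(R_m^2)$ indices, we get a set $I_m$ on which $|E_i\setminus V_i|\to0$ uniformly. Since $|E_i|$ and $|V_i|$ tend to $1$, the proof is complete.
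\end{proof}

\section{From the Partition to the Film}\label{sec:film}

Let $Q_R$ be a square of side $R$. Its position is irrelevant, since $\F_n$ is invariant under in-plane translations. Proposition~\ref{prop:red} and \eqref{eq:part} give
\begin{equation}\label{eq:box}
 \liminf_n\,\inf_v\F_n(v;Q_R)\ge3R^2-8R/p .
\end{equation}
Fix $\delta\in(0,1)$. We measure the distance of $v$ from a hexagonal pattern in an open set $D$ by
\[
 \DD_n(v;D):=\inf_{\mathcal K}\Bigl\{\bigl||D|-\#\mathcal K\bigr|+\sum_{H\in\mathcal K}\Bigl(S_n(v;H)+\int_H|\bar v+y-c_H|^2\dd y\Bigr)\Bigr\}.
\]
Here $\mathcal K$ runs over the families of pairwise disjoint closed regular hexagons of area $1-\delta$ contained in $D$. The empty family shows that $\DD_n(v;D)\le|D|$.

\begin{lemma}\label{lem:stab}
For every $\eps>0$ there is $\eta>0$ with the following property. If $R\ge1/\eta$ and $n$ is large enough, depending on $R$, then $\F_n(v;Q_R)\le(3+\eta)R^2$ implies $\DD_n(v;Q_R)\le\eps R^2$.
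\end{lemma}

\begin{proof}
Suppose that this fails for some $\eps$. For every $m$ there are then a square $Q$ of side $R_m\ge m$ and, along a subsequence in $n$, functions $v_n$ with
\[
 \F_n(v_n;Q)\le(3+1/m)R_m^2,\qquad\DD_n(v_n;Q)>\eps R_m^2 .
\]
Proposition~\ref{prop:red} provides a marked partition $\PP_m$, and Theorem~\ref{thm:part} applies to the sequence $(\PP_m)$. We write $w:=w_{\PP_m}$, and $o(\cdot)$ refers to $m\to\infty$.

Let $H_i'$ be the hexagon $H_i$ shrunk about its center to area $1-\delta$. The areas $|H_i\setminus Q|$ and $|H_i\cap H_j|$, $i\ne j$, tend to zero uniformly on $I_m$. So, for large $m$, each $H_i'$ lies in $Q$, misses all $H_j$ with $j\ne i$, and has distance at least $d=d(\delta)>0$ from all the boundaries $\partial H_j$. Removing $O(R_m)$ indices from $I_m$, we may assume that the $d$-neighborhood of each $H_i$ lies in $Q$. Set
\[
 D:=Q\setminus\bigcup_{i\in I_m}H_i',\qquad W:=\bigcup_{i\in I_m}(E_i\cap H_i).
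\]
The open set $D$ contains the $d$-neighborhood of each $\partial H_i$. By lower semicontinuity of the perimeter, $\HH^1(\partial^*E_i\cap D)\ge2p-o(1)$ uniformly in $i\in I_m$. Almost every point of $\Gamma_{\PP_m}$ lies on the boundary of exactly two cells. Therefore
\[
 \frac2p\HH^1(\Gamma_{\PP_m}\cap D)\ge(2-o(1))R_m^2,\qquad\text{while}\qquad\frac1\mu\int_W|w|^2\ge(1-o(1))R_m^2 .
\]
These two terms exhaust the energy, so that \eqref{eq:lsc} and \eqref{eq:pyth} give
\[
 \limsup_n\Bigl(\sum_{i\in I_m}S_n(v_n;H_i')+\int_Q|\bar v_n-w|^2\Bigr)+\int_{Q\setminus W}|w|^2=o(R_m^2).
\]
On $H_i'\cap E_i$ we have $w+y-c_i=0$. The set $H_i'\setminus E_i$ lies in $Q\setminus W$ and has area $o(1)$. Hence $\sum_i\int_{H_i'}|w+y-c_i|^2=o(R_m^2)$. Testing with the family $(H_i')$ yields $\limsup_n\DD_n(v_n;Q)=o(R_m^2)$, which is a contradiction for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
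Tile the plane by regular hexagons $H$ of unit area, and set
\begin{equation}\label{eq:recovery}
 v(y,s):=-(y-c_H,\,s)\qquad\text{for }y\in H\cap\omega_n,\ 0<s<\rho .
\end{equation}
Then $e(v)=-I$. The set $\omega_n$ meets $(1+o(1))|\omega_n|$ hexagons, so $\F_n(v;\omega_n)\le(3+o(1))|\omega_n|$. Conversely, for fixed $R$ the set $\omega_n$ contains $K_n=(1+o(1))|\omega_n|/R^2$ disjoint translates of $Q_R$. Summing \eqref{eq:box} over them and then letting $R\to\infty$, we obtain $\inf\F_n(\cdot\,;\omega_n)\ge(3-o(1))|\omega_n|$. By \eqref{eq:scaling}, this proves \eqref{eq:main}.

Let now $\F_n(v_n;\omega_n)=(3+o(1))|\omega_n|$. Given $\eps\in(0,1)$, take $\eta$ from Lemma~\ref{lem:stab} and $R:=5/(\eps\eta)$. Since $8/p<5$, by \eqref{eq:box} each of the $K_n$ squares carries an energy of at least $(3-\eps\eta)R^2$ when $n$ is large. Hence at most $(\eps+o(1))K_n$ of them carry more than $(3+\eta)R^2$. We apply Lemma~\ref{lem:stab} to the other squares and join the resulting families of hexagons. This gives $\DD_n(v_n;\omega_n)\le(2\eps+o(1))|\omega_n|$. Thus $\DD_n(v_n;\omega_n)=o(|\omega_n|)$, which is (i) in the rescaled variables.

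Finally, let $X_1,X_2,X_3$ be limits of the three ratios in (ii) along a subsequence. Their sum is $1$. Condition \eqref{eq:regime} persists if we replace $\C$ by $\C/2$ and $\kappa$ by $\lambda\kappa$, with $\lambda>0$ fixed. So \eqref{eq:main} yields
\[
 \tfrac12X_1+\lambda X_2+X_3\ge\lambda^{2/3}\qquad\text{for all }\lambda>0 .
\]
The choice $\lambda=1$ gives $X_1=0$. Then equality holds at $\lambda=1$, and differentiating there gives $X_2=\frac23$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:2d}]
Let $\ell:=(p\kappa/(\mu kt^2))^{1/3}$. Consider \eqref{eq:3d} with thickness $h:=\ell^2$, with foundation stiffness $hk$, and with a positive definite $\C$ whose quadratic form agrees with that of $\mathbb A$ on in-plane strains. The length $\ell$ is unchanged, and \eqref{eq:regime} holds. For $u\in\GSBD^2(\omega)$, the energy \eqref{eq:3d} of the field $(u(x'),-tx_3)$ is, term by term, $h$ times \eqref{eq:2d}. The competitor \eqref{eq:recovery} is of this form. All the assertions thus follow from Theorem~\ref{thm:main}.
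\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:cell}}\label{app}

Let $P=pL$ be the length of the curve. Denote by $l_j$ and $d_j$ the lengths of the arcs and of their chords. The polygon formed by the chords has signed area $B=A-\sum_jx_j$, which vanishes if $N=2$. We set $Z:=\sum_j|x_j|$ and $\Pi_N:=4N\tan(\pi/N)$. Recall that the isoperimetric inequality holds for the signed area of any closed Lipschitz curve.

\begin{lemma}\label{lem:curves}
We have
\begin{align}
 4\pi(|B|+Z)&\le P^2,\label{eq:A1}\\
 \Pi_N|B|&\le P^2&&\text{if }N\ge3,\label{eq:A2}\\
 \Pi_N|B|+(4\pi Z/P)^2&\le P^2&&\text{if }N\ge5.\label{eq:A3}
\end{align}
\end{lemma}

\begin{proof}
By scaling, and reversing the orientation if needed, we may assume $P=1$ and $B\ge0$. Reflecting the arcs with $x_j<0$ across their chords, as in \cite{Hal}, gives \eqref{eq:A1}.

Let $\alpha:=\pi/N$, $D:=\sum_jd_j$, and $V:=\sum_j(d_j-D/N)^2$. Replace each chord by the circular arc with central angle $2\alpha$ and positive secant area. The isoperimetric inequality for the new curve reads
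\[
 B+\frac{\alpha-\sin\alpha\cos\alpha}{4\sin^2\alpha}\Bigl(\frac{D^2}N+V\Bigr)\le\frac{\alpha^2D^2}{4\pi\sin^2\alpha},
\]
that is, $\Pi_NB+N(2\alpha/\sin2\alpha-1)V\le D^2$. Since $2\alpha/\sin2\alpha\ge1+\frac23\alpha^2$, we obtain
\begin{equation}\label{eq:deficit}
 \Delta:=1-\Pi_NB\ge1-D^2+2\alpha V\ge0 .
\end{equation}
This contains \eqref{eq:A2}.

Let $N\ge5$. We have to show that $4\pi Z\le\sqrt\Delta$. Put $\zeta:=\tan\alpha/\alpha-1$. Both $\zeta$ and $\zeta^2/\alpha$ increase with $\alpha$, so that $\zeta<0.157$ and $\zeta^2/(2\alpha)<0.02$. If $\zeta\le\sqrt\Delta\le1$, then \eqref{eq:A1} gives
\[
 4\pi Z\le\frac{\zeta+\Delta}{1+\zeta}\le\sqrt\Delta .
\]
Otherwise $\Delta<\zeta^2$, and \eqref{eq:deficit} yields $V<0.02$ and $1-D\le\Delta/1.98<0.013$. The vector $(l_j-1/N)_j$ is the orthogonal projection of $(d_j)_j+(l_j-d_j)_j$ onto the vectors of zero mean. Its norm is therefore at most $\sqrt V+1-D<0.16$, and
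\[
 \sum_jl_j^3\le\frac1{N^2}+\frac3N\,0.16^2+0.16^3<0.06 .
\]
Parametrize the $j$th arc by arc length as $(\gamma_1,\gamma_2)$, with the chord along the positive first axis. Then $\gamma_2$ vanishes at both ends, and $(\gamma_2')^2\le2(1-\gamma_1')$. Hence
\[
 |x_j|\le\int_0^{l_j}|\gamma_2|\dd s=\int_0^{l_j}\Bigl(\frac{l_j}2-s\Bigr)|\gamma_2|'\dd s\le\Bigl(\frac{l_j^3}{12}\cdot2(l_j-d_j)\Bigr)^{1/2}.
\]
By the Cauchy--Schwarz inequality, $Z^2\le\frac16(1-D)\sum_jl_j^3\le\Delta/198$. Since $16\pi^2<198$, this proves \eqref{eq:A3}.
\end{proof}

The numbers $\sigma_N:=\sqrt{\Pi_N}/p$ decrease to $\sigma$. We need the values
\begin{gather*}
 \sigma_3^2=6,\qquad\sigma_4^2=8/\sqrt3,\qquad2.048<\sigma_5<2.0481,\qquad\sigma_6=2,\\
 \sigma_7>1.9729,\qquad\sigma_8>1.956,\qquad\sigma_9>1.944,\qquad\sigma^2=2\pi/\sqrt3 .
\end{gather*}

\begin{proof}[Proof of Lemma~\ref{lem:cell}]
Let $T_\pm:=\sum_j\min\{x_j^\pm,\frac14\}$, where $x_j^\pm$ are the positive and negative parts. Set $s:=T_--T_+$ and $d:=0.03(6-N)\le0.12$. We must show that $L-s\ge\varphi(A)+d$. By \eqref{eq:dido} and \eqref{eq:A1},
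\begin{equation}\label{eq:basic}
 T_-\le\tfrac38L,\qquad L^2\ge\sigma^2(A+2T_-).
\end{equation}
If $A<1/30$, then $d\le0$ and $L-s\ge\frac58\sigma\sqrt A\ge\varphi(A)$ by \eqref{eq:small}. So let $A\ge1/30$, $a:=\min\{A,\frac32\}$, and $r:=\sqrt a$. We assume that
\begin{equation}\label{eq:contra}
 L-s<q(a)+d
\end{equation}
and derive a contradiction.

\emph{Step 1: bounds on the secant areas.} The number $M:=L-T_-$ satisfies $M\le L-s<2.38$ and $T_-\le0.6M$. Let $g(\theta):=(M+\theta)^2/\sigma^2-2\theta$, so that $g(T_-)\ge a$ by \eqref{eq:basic}. For $0\le\theta\le\min\{T_-,0.4\}$ we have $2M+T_-+\theta<6.6<2\sigma^2$, whence $g(\theta)\ge g(T_-)$. For such $\theta$, therefore,
\begin{equation}\label{eq:M}
 M\ge\sigma\sqrt{a+2\theta}-\theta .
\end{equation}
Taking $\theta=0$ and using \eqref{eq:contra} and \eqref{eq:large}, we find
\[
 T_+=L-s-M<0.12+0.0954\,r-\tfrac13(r-1)^2<\tfrac14 .
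\]
Thus no positive secant area is truncated, and
\begin{equation}\label{eq:B}
 B\ge a+s,\qquad Z\ge|s| .
\end{equation}
If $N\le3$, then $s\le0.75$. If $N\ge4$, then $s<0.4$. Indeed, otherwise \eqref{eq:M} would give
\[
 L-s\ge\sigma\sqrt{a+0.8}-0.4\ge\min\{1+a,\,2.26\}+0.07>q(a)+d ,
\]
where by concavity and monotonicity it suffices to check the second inequality at $a=0$ and $a=1.26$.

\emph{Step 2: the case $N\le4$.} Let $(\bar\sigma,\bar s,\beta)$ be $(\sigma_4,0.4,0.21)$ if $N=4$, and $(\sigma_3,0.75,0.39)$ if $N\le3$. In both cases $\bar\sigma^2(1-\beta)\ge\sigma^2$. If $s\le-\beta a$, we use $L\ge\sigma r$. If $-\beta a\le s\le\bar s$, then \eqref{eq:A2} and \eqref{eq:B} give $L-s\ge\bar\sigma\sqrt{a+s}-s$, which is concave in $s$. Either way,
\[
 L-s\ge\min\bigl\{\sigma r+\beta r^2,\ \bar\sigma\sqrt{a+\bar s}-\bar s\bigr\}.
\]
By \eqref{eq:large}, the first entry exceeds $q(a)$ by at least
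\[
 \bigl(\beta+\tfrac13\bigr)r^2-0.7621\,r+\tfrac13\ge\frac13-\frac{0.5808}{4\beta+4/3}.
\]
This is greater than $0.066$ for $N=4$, and than $0.13$ for $N\le3$. By the Cauchy--Schwarz inequality, the second entry exceeds $2r\ge q(a)$ by at least $\sqrt{(\bar\sigma^2-4)\bar s}-\bar s$. This is greater than $0.09$ for $N=4$, and than $0.47$ for $N\le3$. All these bounds exceed $d$, contradicting \eqref{eq:contra}.

\emph{Step 3: the case $N\ge5$.} Set
\[
 b:=L/\sigma_N,\qquad X:=b^2-a-s,\qquad Y:=X+0.96(a-1)^2 .
\]
By \eqref{eq:A3} and \eqref{eq:B}, $X\ge\sigma^4s^2/(\sigma_N^2L^2)\ge3.13\,s^2/L^2$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:CS}
 (|a-1|+|s|)^2\le(1.042+0.32L^2)\,Y .
\end{equation}
We claim that $Y\ge1.1(b-1)^2$.

Let first $b\le1$. Then $0\le1-b^2\le|a-1|+|s|$ and $0.32L^2\le1.35b^2$. Moreover $b\ge\sigma r/\sigma_5\ge0.16$, and $(1+b)^2\ge1.1(1.042+1.35b^2)$ on $[0.16,1]$. So the claim follows from \eqref{eq:CS}.

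Let now $b>1$. By \eqref{eq:contra} and Step 1 we have $L<2.7$, and so $b<1.42$. We may assume that $X<1.1(b-1)^2$. Then
\[
 2(b-1)=(a-1)+s+X-(b-1)^2\le|a-1|+|s|+0.05(b-1).
\]
Hence \eqref{eq:CS} gives $1.95^2(b-1)^2\le3.375\,Y$, and the claim follows again.

Finally, the definition of $q$ gives the identity $2b-s-q(a)=Y-(b-1)^2$. Therefore
\[
 L-s-q(a)\ge(\sigma_N-2)b+0.1(b-1)^2\ge(\sigma_N-2)-2.5(\sigma_N-2)^2 .
\]
For $N=5,6,7,8,9$ the right-hand side is at least $0.042$, $0$, $-0.029$, $-0.049$, $-0.064$, respectively. For $N\ge10$ it is at least $-0.119$, because $\sigma_N>\sigma$. In every case it is at least $d$, which contradicts \eqref{eq:contra}.
\end{proof}

\end{document}
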